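\documentclass[12pt]{amsart}
\usepackage{amssymb,amsmath,amsthm,fullpage,hyperref}

\newtheorem{maintheorem}{Theorem}
\newtheorem{proposition}{Proposition}[section]
\newtheorem{theorem}[proposition]{Theorem}
\newtheorem{lemma}[proposition]{Lemma}
\newtheorem{corollary}[proposition]{Corollary}
\newtheorem{fact}[proposition]{Fact}
\newtheorem*{claim*}{Claim}
\theoremstyle{definition}
\newtheorem{remark}[proposition]{Remark}

\DeclareMathOperator{\trdeg}{tr.deg}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\Aut}{Aut}
\DeclareMathOperator{\Gal}{Gal}
\DeclareMathOperator{\Mor}{Mor}
\DeclareMathOperator{\PGL}{PGL}
\DeclareMathOperator{\HF}{HF}
\DeclareMathOperator{\ord}{ord}
\DeclareMathOperator{\rr}{rr}
\DeclareMathOperator{\I}{I}
\DeclareMathOperator{\D}{D}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Pbb}{\mathbb{P}}
\newcommand{\g}{\mathfrak{g}}
\newcommand{\mf}{\mathfrak{m}}
\newcommand{\Oc}{\mathcal{O}}
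\newcommand{\Cc}{\mathcal{C}}
\newcommand{\Bc}{\mathcal{B}}
\newcommand{\Fc}{\mathcal{F}}
\newcommand{\Gc}{\mathcal{G}}
\newcommand{\Zc}{\mathcal{Z}}
\newcommand{\Fb}{\mathbf{F}}
\newcommand{\Db}{\mathbf{D}}
\newcommand{\Gb}{\mathbf{G}}
\newcommand{\Hb}{\mathbf{H}}
\newcommand{\ab}{\mathbf{a}}
\newcommand{\bs}{{\boldsymbol{\sigma}}}
\newcommand{\pf}{{\rm perf}}

\begin{document}
\title[First-Order Reconstruction]{Abelian-by-Central Galois Groups of Function Fields:\\ First-Order Reconstruction}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Let $K$ be a function field of dimension at least two over an algebraically closed field of characteristic $\neq\ell$. We show that the perfect closure of $K$ is first-order interpretable in the system of finite quotients of its mod-$\ell$ abelian-by-central Galois group, by formulas which depend only on $\ell$. This carries out the first-order version of Bogomolov's program proposed by Topaz. We also show that the original language of commuting-liftable pairs cannot distinguish any two surfaces over a given base field, and that it interprets the field once the open subgroups of index $\ell$ are added.
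\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

\emph{Bogomolov's program} \cite{Bog91} asks for the reconstruction of a higher-dimensional function field over an algebraically closed field from its abelian-by-central Galois group. Over $\overline{\mathbb F}_p$ this was achieved by {\sc Bogomolov-Tschinkel} \cite{BT08,BT11} and {\sc Pop} \cite{Pop12}. A mod-$\ell$ version, in dimension $\geq5$ and with additional data, is due to {\sc Topaz} \cite{Top16}. Two recent preprints of {\sc OpenAI} \cite{OAIa,OAIb} prove the pro-$\ell$ and the mod-$\ell$ isomorphism theorems over every algebraically closed field of characteristic $\neq\ell$.

An isomorphism theorem says that the group determines the field. It does not say that the field can be described inside the group by a finite recipe. In \cite{Top15}, Topaz proposed to develop an \emph{effective, first-order} version of the program. He took the first step by defining the inertia and decomposition groups of quasi-divisorial valuations in a language of commuting-liftable pairs. As far as we know, the global step has remained open for every base field, including $\overline{\mathbb F}_p$.

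The present paper supplies the global step, in all dimensions $\geq2$ and over all algebraically closed fields of characteristic $\neq\ell$. The outcome depends on the language. In the language of \cite{Top15}, which ignores the topology, the global step is impossible. It becomes possible after adding one sort for the open subgroups of index $\ell$. In the language of finite quotients, one list of formulas works for all function fields at once.

\subsection{C-pairs}

Fix a prime $\ell$ and put $\Lambda:=\Z/\ell$. Throughout, $K|k$ and $L|l$ denote function fields of transcendence degree $\geq2$ over algebraically closed fields of characteristic $\neq\ell$, and $d:=\trdeg(K|k)$. For any field $M$ we put
\[ V(M):=M^\times/M^{\times\ell},\qquad \g(M):=\Hom(V(M),\Lambda). \]
We write $V(M)$ additively, denote the class of $x$ by $[x]$, and give $\g(M)$ the topology of pointwise convergence. Two elements $\sigma,\tau\in\g(M)$ form a {\bf C-pair} if
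\[ \sigma(x)\tau(1-x)=\sigma(1-x)\tau(x)\quad\text{for all } x\in M\smallsetminus\{0,1\}. \]
We abbreviate $V:=V(K)$ and $\g:=\g(K)$, and let $\Cc\subset\g^2$ be the set of C-pairs.

Let $\Gc_K^c$ be the {\bf mod-$\ell$ abelian-by-central Galois group} of $K$, that is, the quotient of the absolute Galois group by the third term of its $\ell$-Zassenhaus filtration. Once a primitive $\ell$-th root of unity is chosen, Kummer theory identifies $\g$ with the Frattini quotient of $\Gc^c_K$, and $\Cc$ with the set of pairs which have commuting lifts \cite[Fact 1.2]{Top15}. These objects are the same for $K$ and for its perfect closure $K^\pf$, so only $K^\pf$ can be recovered.

\subsection{Three Languages}

We attach three first-order structures to the pair $(\g,\Cc)$.
\begin{enumerate}
\item The {\bf group structure} $\Gb(K):=(\g;+,\Cc)$ is the one considered in \cite{Top15}.
\item The {\bf dual structure} $\Db(K)$ is $\Gb(K)$ with a second sort $(V;+)$ and the pairing $\g\times V\to\Lambda$. The new sort amounts to the open subgroups of index $\ell$.
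\item The {\bf system of finite quotients} $\Fb(K)$ has as its universe the cosets of the open subgroups of $\g$. It is endowed with inclusion, with the sum of cosets, and with the binary relation $(P\times Q)\cap\Cc\neq\varnothing$.
\end{enumerate}
The structure $\Fb(K)$ has the same cardinality as $K$, and its formulas cannot quantify over elements of $\g$. It contains $V$, if we identify $a\neq0$ with the coset $\{\sigma:\sigma(a)=1\}$ and $0$ with $\g$.

One can read $\Fb(K)$ off the cosets of the open normal subgroups of $\Gc_K^c$ in a first-order way. Indeed, by compactness, $P\times Q$ meets $\Cc$ if and only if $P$ and $Q$ have commuting lifts in every finite quotient of $\Gc^c_K$ which lies above them. This is the language of {\sc Cherlin-van den Dries-Macintyre} \cite{CDM81}, except that we use a single sort for quotients of all orders.

For a structure $\mathbf M$, we write $\HF(\mathbf M)$ for $\mathbf M$ together with the hereditarily finite sets built on it. First-order logic in $\HF(\mathbf M)$ is \emph{weak second-order logic} in $\mathbf M$: one may speak about integers and finite sequences.

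\subsection{Main Theorems -- Interpreting the Field}

\begin{maintheorem}\label{main:finite}
There is a finite list of formulas, depending only on $\ell$, such that the following hold for every $K|k$:
\begin{enumerate}
\item The first formula defines a non-empty set of parameters in $\Fb(K)$.
\item For every parameter in this set, the other formulas interpret the pair of fields $K^\pf|k$ in $\Fb(K)$, together with a $\Lambda^\times$-multiple of the canonical map $(K^\pf)^\times\to V$.
\end{enumerate}
Moreover, $\Fb(K)$ and $\HF(K^\pf|k)$ are bi-interpretable with parameters.
\end{maintheorem}

Thus, in characteristic zero for instance, there is one sentence which holds in $\Fb(K)$ exactly when $K$ is rational over $k$. Theorem \ref{main:finite} also makes the reconstruction effective in the sense of computability theory.

\begin{corollary}\label{cor:effective}
There are an integer $n$ and an algorithm, both depending only on $\ell$, with the following property. Let $K$ be countable, and suppose that the product $\mathrm K^M_1(K)/\ell\times\mathrm K^M_1(K)/\ell\to\mathrm K^M_2(K)/\ell$ and the two group laws are given on the natural numbers. Then the algorithm computes a copy of $K^\pf|k$ from the $n$-th Turing jump of these data.
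\end{corollary}

Our second theorem needs no quantifier over open subgroups of unbounded index, and it has a version in the pure language of groups. Fix a prime $q\equiv1\bmod\ell$. Let $K^c$ be the field with $\Gal(K^c|K)=\Gc^c_K$, put $K':=K(\sqrt[\ell]{K})$, and define
\[ \Pi_K:=\Gal\bigl(K^c\cdot K'(\sqrt[q]{K'})\,|\,K\bigr). \]
This is a metabelian group of exponent dividing $\ell^2q$. Whenever it is used, we assume that the characteristic is $\neq q$.

\begin{maintheorem}\label{main:dual}
The pair $K^\pf|k$ is interpretable with parameters in $\Db(K)$. It is also interpretable with parameters in $\Pi_K$, regarded as an abstract group.
\end{maintheorem}

\subsection{Main Theorem -- Elementary Equivalence}

\begin{maintheorem}\label{main:sentence}
Let $\mathbf M(K)$ be one of $\Fb(K)$, $\Db(K)$ and the abstract group $\Pi_K$. For every $K|k$ there is a sentence $\varphi$, true in $\mathbf M(K)$, with the following property. Suppose that $\varphi$ holds in $\mathbf M(L)$, and that one of the following conditions is satisfied:
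\begin{enumerate}
\item $k$ has finite transcendence degree over its prime field.
\item $l\cong k$.
\end{enumerate}
Then $L^\pf|l$ is isomorphic to $K^\pf|k$.
\end{maintheorem}

For example, two complex varieties of dimension $\geq2$ are birational as $\mathbb Q$-schemes as soon as their groups $\Pi$ are elementarily equivalent. For $\ell=2$ and $q=3$ these are metabelian groups of exponent dividing $12$.

\subsection{Main Theorem -- The Topology Is Needed}

\begin{maintheorem}\label{main:negative}
Let $K$ and $L$ be any two function fields of transcendence degree two over $k$. Then $\Gb(K)\cong\Gb(L)$. The same holds for the pro-$\ell$ structures of \cite{Top15}, in which $\Lambda$ is replaced by $\Z_\ell$.
\end{maintheorem}

Hence no recipe, first-order or otherwise, recovers the function field of a surface from $\Gb(K)$.

\subsection{Methods and Earlier Work}

The local theory is taken from \cite{Top15}. The geometric outline of the global theory is that of \cite{OAIa,OAIb}. One counts points on residue curves over $\overline{\mathbb F}_p$, bounds degrees by the Hurwitz formula (an idea which goes back to \cite{BT11}), obtains pencils from an incidence variety, and evaluates functions by blowing up a point. We prove the versions that we need, and we do not use the isomorphism theorems of loc.\ cit. Lemma \ref{lem:approx} is a form of Pop's density theorem \cite{Pop15}, and the use of one-dimensional subfields to detect divisorial valuations follows \cite{Pop15,Top16}.

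The new difficulty is that this outline quantifies over valuations, which are infinite objects, and over infinite subsets of $V$. We replace the first quantifier by a Baire category quantifier on certain compact families of valuations. By the method of {\sc Vaught} \cite{Vau74}, such a quantifier can be evaluated in finite quotients. This works because the valuations on which points can be counted turn out to be generic in these families (Proposition \ref{prop:test}). The resulting formula defines the one-dimensional subfields directly, with no quantifier over infinite sets. We then define the morphisms between the corresponding curves, and extract the field from the group $\PGL_2(k)$.

\begin{remark}
The formulas in Theorem \ref{main:dual} may depend on $K$, and Theorem \ref{main:negative} is proved only for surfaces. We do not decide whether $K^\pf$ is interpretable in the mod-$\ell$ Milnor ring without the use of finite sets.
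\end{remark}

\section{Minimized Decomposition Theory and Residue Curves}

\subsection{The Local Theory}

Let $M|\kappa$ be a function field over an algebraically closed field of \emph{any} characteristic. For a valuation $v$ of $M$ we use the standard notation $\Oc_v$, $\mf_v$, $U_v$, $U_v^1$, $vM$, $Mv$. The {\bf minimized inertia} and {\bf decomposition} groups $\I_v\subset\D_v\subset\g(M)$ are the annihilators of $U_v$ and $U_v^1$. Let $\rr(v)$ be the rational rank of the torsion-free group $vM/v\kappa$. Then $\dim\I_v\leq\rr(v)$, and Abhyankar's inequality reads
\[ \rr(v)+\trdeg(Mv|\kappa v)\leq\trdeg(M|\kappa). \]
In the case of equality, $vM/v\kappa$ and $Mv|\kappa v$ are finitely generated.

A {\bf C-set} is a subset of $\g(M)$ in which all pairs are C-pairs. The {\bf centralizer} of $\Sigma\subset\g(M)$ is the subspace of elements which form a C-pair with every element of $\Sigma$. We call $\Sigma$ {\bf valuative} if it lies in some $\I_v$. The following is contained in \cite[Theorems 2, 2.3, 5.4, Lemmas 2.1, 3.1, 3.3, 3.5, and the proof of Lemma 3.4]{Top15}.

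\begin{fact}\label{fact:local}
In the context above, the following hold:
\begin{enumerate}
\item One has $\D_v/\I_v=\g(Mv)$, and $\I_{w\circ v}/\I_v=\I_w$ for valuations $w$ of $Mv$. Two elements of $\D_v$ form a C-pair if and only if their images in $\g(Mv)$ do.
\item For valuative $\Sigma$, there is a coarsest valuation $v_\Sigma$ with $\Sigma\subset\I_{v_\Sigma}$, and $\D_{v_\Sigma}$ is the centralizer of $\Sigma$. An element $t\in M^\times$ is a $v_\Sigma$-unit if and only if $\Sigma$ kills $t$, and kills $(t-x)/(1-x)$ for every $x\in M^\times$ which it does not kill. If $vM$ has no non-trivial $\ell$-divisible convex subgroup, then $v=v_{\I_v}$.
\item A C-set whose centralizer is not a C-set is valuative.
\item A linearly independent C-pair lies in $\D_v$ for some $v$ with $\I_v\neq0$.
\item If $v,w$ are incomparable, with finest common coarsening $u$, then $\D_v\cap\D_w=\I_u$.
\item The largest dimension of a subspace which is a C-set is $\trdeg(M|\kappa)$.
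\end{enumerate}
\end{fact}

By (2), for fixed $t\in M^\times$, the condition $v_\bs(t)\neq0$ is \emph{open} among valuative tuples $\bs$.

\begin{lemma}\label{lem:bounded}
There is an integer $m_0$ such that an element of $\g(M)$ is valuative as soon as it agrees with some valuative element on each set of at most $m_0$ elements of $M^\times$. In particular, the valuative elements form a closed set.
\end{lemma}
\begin{proof}
The description of the units in Fact \ref{fact:local}(2) is valid over any field \cite[Lemma 3.1]{Top15}, and $\Oc_v=U_v\cup(U_v-1)$. So being valuative is a first-order property of a field with a character $\sigma$. It passes to subfields. By the \L o\'s-Tarski theorem it is expressed by a universal sentence, and each instance of that sentence involves a bounded number of values of $\sigma$. (The theory of rigid elements \cite{AEJ87} gives an explicit sentence.)
\end{proof}

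\subsection{Approximating Inertia}

\begin{lemma}\label{lem:approx}
Let $w$ be a valuation of $M$ with $\rr(w)=\trdeg(M|\kappa)=:r$, and let $0\neq\tau\in\I_w$. Then every neighbourhood of $\tau$ contains an element of some $\I_u$ with $\rr(u)=1$ and $\trdeg(Mu|\kappa u)=r-1$. If $w\kappa\neq0$, it contains infinitely many such elements.
\end{lemma}
\begin{proof}
Choose $t_1,\dots,t_r$ whose values form a basis of $wM/w\kappa$. Put $M_0:=\kappa(t_1,\dots,t_r)$ and $w_0:=w|_{M_0}$, so that $w|w_0$ is immediate. By the generalized stability theorem \cite[Theorem 1.1]{Kuh10}, a valued function field without transcendence defect over an algebraically closed field is defectless. Hence $M$ lies in the henselization of $(M_0,w_0)$.

Choose $z\in\mf_w$ which is a unit for the other prolongations of $w_0$. Its characteristic polynomial $f$ for $M|M_0$ has $w_0$-integral coefficients, and the reduction of $f$ has a simple root at $0$. In particular $M=M_0(z)$. By Hensel's lemma, every valuation of $M_0$ for which $f$ has these two properties has an immediate prolongation $u$ to $M$ with $u(z)>0$.

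Let $B\subset M^\times$ be finite. For $b\in B$ choose a monomial $m_b=ct^n$, with $c\in\kappa^\times$ and $n\in\Z^r$, such that $w(b)=w(m_b)$. The valuations $u$ with $u(z)>0$ and $u(b)\neq u(m_b)$ for some $b\in B$ form a compact set in the patch topology, and none of them restricts to $w_0$. So all valuations in some patch neighbourhood $\mathcal N$ of $w_0$ have an immediate prolongation $u$ with $u(b)=u(m_b)$ for all $b\in B$.

A non-zero polynomial in the $t_i$ has a unique term of least $w$-value. Hence there are finitely many non-constant monomials $c_jt^{n_j}\in\mf_w$ such that $\mathcal N$ contains every valuation which prolongs $w|_\kappa$ and is positive on them. We choose $\gamma\in(w\kappa)^r$, and $\nu\in\Z^r$ with $\nu_i\equiv\tau(t_i)\bmod\ell$, as follows.
\begin{itemize}
\item If $w\kappa=0$, take $\gamma=0$ and take $\nu$ in the non-empty open cone $n_j\cdot\nu>0$.
\item If $w\kappa\neq0$, take all $\nu_i>0$ and take $\gamma$ with $w(c_j)+n_j\cdot\gamma>0$. This is possible because a non-zero divisible ordered group is existentially closed. Each $\gamma_i$ can take infinitely many values.
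\end{itemize}
Order $w\kappa\times\Z$ lexicographically. The monomial valuation with $t_i\mapsto(\gamma_i,\nu_i)$ lies in $\mathcal N$; let $u$ be its prolongation as above. Since $\nu\neq0$, one has $\rr(u)=1$ and $\trdeg(Mu|\kappa u)=r-1$. The second coordinate of $u$, taken modulo $\ell$, is an element $\sigma\in\I_u$ which agrees with $\tau$ on $B$.

In the second case, choose $i$ with $\ell\nmid\nu_i$. For $c\in\kappa$ one has $\sigma(t_i-c)\neq0$ if and only if $w(c)>\gamma_i$. So different values of $\gamma_i$ give different $\sigma$.
\end{proof}

We now return to $K|k$, and define
\[ J:=\text{the closure of }\{\sigma\in\g:\text{the centralizer of $\sigma$ is not a C-set}\}. \]
Every element of $J$ is valuative, by Fact \ref{fact:local}(3) and Lemma \ref{lem:bounded}. If $Ku|ku$ is a function field of positive transcendence degree, then $\I_u\subset J$ by Fact \ref{fact:local}(1),(6). Lemma \ref{lem:approx} therefore gives $\I_w\subset J$ whenever $\rr(w)=d$.

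\subsection{Curve Valuations}

A {\bf curve tuple} is a linearly independent C-set $\bs=(\sigma_1,\dots,\sigma_{d-1})$ whose centralizer has dimension $>d$. It is valuative by Fact \ref{fact:local}(3),(6), and we call $v=v_\bs$ a {\bf curve valuation}. Since $\D_v\neq\I_v$, Abhyankar's inequality shows that $\rr(v)=d-1$, that $\I_v=\langle\bs\rangle$, and that $Kv$ is the function field of a smooth projective curve $Y_v$ over $kv$. Conversely, a valuation with $\rr(v)=d-1$ and $\trdeg(Kv|kv)=1$ is a curve valuation if $vK$ has no non-trivial $\ell$-divisible convex subgroup.

A class $a\in V$ killed by $\I_v$ has a {\bf residue} $a_v\in V(Kv)$, which vanishes exactly when $\D_v$ kills $a$. We say that $v$ is {\bf faithful} on a subspace $A\subset V$ if the residue map is defined and injective on $A$. Let $J_v$ be the image of $J\cap\D_v$ in $\g(Kv)$, and put
\begin{align*}
s_v(a)&:=\text{the number of lines in $J_v$ which do not kill $a_v$},\\
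h_v&:=\text{the dimension of the annihilator of $J_v$ in $V(Kv)$}.
\end{align*}
Any assertion about $s_v(a)$ is understood to include that $\I_v$ kills $a$. We call $v$ a {\bf test valuation} if $kv$ is algebraic over a finite field.

\begin{lemma}\label{lem:count}
Let $v$ be a curve valuation. Then the following hold:
\begin{enumerate}
\item $J_v$ is the set of all valuative elements of $\g(Kv)$.
\item If $v$ is a test valuation, then $s_v(a)$ is the number of points of $Y_v$ at which $a_v$ has order $\not\equiv0\bmod\ell$. If moreover $kv$ has characteristic $\neq\ell$, then $h_v$ is twice the genus of $Y_v$.
\item $v$ is a test valuation if and only if $0<s_v(a)<\infty$ for some $a$.
\end{enumerate}
\end{lemma}
\begin{proof}
If $\tau\in\I_w\cap\D_v$ does not lie in $\I_v$, then $w$ refines $v$ by Fact \ref{fact:local}(5), so the image of $\tau$ is valuative. Conversely, if $w$ is a valuation of $Kv$ with $\I_w\neq0$, then $\rr(w\circ v)=d$ and $\I_{w\circ v}\subset J$. This proves (1).

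For a test valuation, the non-trivial valuations of $Kv$ are the points of $Y_v$, and the unramified classes form the group $\mathrm{Pic}(Y_v)[\ell]$. This gives (2) and one direction of (3).

Finally, suppose that $kv$ has a non-trivial valuation, and that $\tau\in\I_w\subset\g(Kv)$ does not kill $a_v$. After refining $w$ we may assume that it is non-trivial on $kv$. Then $s_v(a)=\infty$ by Lemma \ref{lem:approx} applied to $Kv|kv$.
\end{proof}

\section{Definability in Finite Quotients}

\subsection{Finite Sets}

For $a,b\in V$ we write $a\perp b$ if $\sigma(a)\tau(b)=\sigma(b)\tau(a)$ for all $(\sigma,\tau)\in\Cc$. For $A\subset V$, let $A^\perp$ be the subspace of all $b$ with $a\perp b$ for every $a\in A$. Since $[x]\perp[1-x]$, one has
\begin{equation}\label{eq:C}
\Cc=\bigcap_{a\perp b}\{(\sigma,\tau):\sigma(a)\tau(b)=\sigma(b)\tau(a)\}.
\end{equation}
We put $\Hb:=\HF(V;+,\perp)$.

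\begin{lemma}\label{lem:coding}
For each $m$, the finite subsets of $V^m$ are uniformly definable in $(V;+)$ endowed with a sort for its finite subspaces. The structure $\Fb(K)$ interprets $\Hb$, by formulas which depend only on $\ell$.
\end{lemma}
\begin{proof}
A linear map between finite subspaces with zero intersection is coded by its graph. As $V$ is infinite, every linear map between finite subspaces is a composite of two such maps.

Given $n$, choose a finite subspace $E$ with an endomorphism $T$, such that $E$ is the direct sum of $n$ pairwise non-isomorphic simple $\Lambda[T]$-modules. Let $e=e_1+\dots+e_n$ have non-zero components. The set $\{e_1,\dots,e_n\}$ is uniformly definable from $E,T,e$. Namely, it consists of the $E'$-components of $e$ for the $T$-stable decompositions $E=E'\oplus E''$ with $E'$ simple. Every $n$-element subset of $V^m$ is the image of this set under an $m$-tuple of linear maps. This proves the first assertion.

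In $\Fb(K)$ the open subgroups are the cosets with $P+P=P$, and they correspond to the finite subspaces of $V$. Both $a+b$ and the relation $a\perp b$ are read off in the quotient dual to $\langle a,b\rangle$, which has order at most $\ell^2$. Finally, a hereditarily finite set is coded by a finite labelled graph with vertices in $V$.
\end{proof}

Until the end of \S\ref{sec:field}, {\bf definable} means definable in $\Hb$ by a formula which does not depend on $K$, and all families are indexed by definable sets.

\subsection{Closed Sets}

A {\bf condition} $p$ of length $n$ consists of a finite subspace of $V$ and $n$ linear forms on it. Let $[p]\subset\g^n$ be the clopen set of tuples which extend $p$. We say that a family of closed sets $Z_i\subset\g^{n(i)}$ is {\bf presented} if the relation $[p]\cap Z_i\neq\varnothing$ between $p$ and $i$ is definable. For such families, emptiness and inclusion are definable.

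\begin{lemma}\label{lem:presented}
Presented families are preserved by images and inverse images under coordinate projections, by intersections over definable index sets, and by closures of unions over definable index sets. The sets $\Cc$ and $J$ are presented, and the integer $d$ is definable.
\end{lemma}
\begin{proof}
Only intersections need an argument. By compactness, $[p]$ meets $\bigcap Z_i$ if and only if $p$ has, on every larger finite subspace, an extension $p'$ such that $[p']$ meets each $Z_i$.

Now $\Cc$ is presented by \eqref{eq:C}. The set $J$ is the closure of the union, over all $p$ with $[p]\cap\Cc=\varnothing$, of the sets
\[ \{\sigma:(\sigma,\tau_1),(\sigma,\tau_2)\in\Cc\text{ for some }(\tau_1,\tau_2)\in[p]\}. \]
Finally, $d$ is the largest length of a condition $p$ with independent entries such that $[p]$ contains a C-set.
\end{proof}

Conditions of length one are the elements of $\Fb(K)$. So Lemmas \ref{lem:coding} and \ref{lem:presented} give a bi-interpretation between $\Fb(K)$ and $\Hb$.

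Let $p$ be a condition of length $d-1$ with independent entries, and let $A\subset V$ be a finite subspace of dimension $\geq2$. The {\bf cell} $\Omega(p,A)$ is the set of C-sets $\bs\in[p]$ which kill $A$, and whose centralizer kills no non-zero element of $A$. Equivalently, it is the set of curve tuples $\bs\in[p]$ such that $v_\bs$ is faithful on $A$. Cells form a presented family of compact sets. Every curve tuple lies in cells which are contained in any given neighbourhood of it.

\subsection{The Category Quantifier}

A property of $\bs\in\g^n$ is {\bf arithmetical} if it is expressed by a formula of $\Hb$ in which additional atomic formulas ``$\bs\in[p]$'' are allowed, with $p$ a variable. Membership in a presented set $Z$ is arithmetical: it says that every $[p]$ containing $\bs$ meets $Z$.

In particular, for a curve tuple $\bs$ with valuation $v$, the properties ``$[p]$ meets $\D_v$'' and ``$[p]$ meets $J\cap\D_v$'' are arithmetical. Hence so are faithfulness and the inequalities $h_v\geq N$ and $s_v(a)\geq N$, with $N$ a variable. For instance, the last one says that $\bs$ kills $a$, and that some finite subspace carries $N$ linear forms which take the value $1$ on $a$, are distinct modulo $\langle\bs\rangle$, and extend to elements of $J\cap\D_v$. By Lemma \ref{lem:count}(3), being a test valuation is arithmetical too.

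\begin{lemma}\label{lem:category}
Let $\varphi(\bs)$ be arithmetical, possibly with parameters. There is a formula of $\Hb$ which, for all countable $K$ and all cells $\Omega$, expresses that $\varphi$ holds on a comeagre subset of $\Omega$.
\end{lemma}
\begin{proof}
This is the argument of \cite{Vau74}. The space $\Omega$ is compact and metrizable, and arithmetical sets are Borel. Write $p\Vdash\varphi$ if $[p]\cap\Omega\neq\varnothing$ and $\varphi$ holds on a comeagre subset of $[p]\cap\Omega$. We show by induction that this relation is definable, considering only conditions which meet $\Omega$.

One has $p\Vdash(\bs\in[p'])$ if and only if $[p]\cap\Omega\subset[p']$. The relation $\Vdash$ commutes with conjunction, and also with universal quantification because $\Hb$ is countable. By the Baire property, $p\Vdash\neg\varphi$ if and only if there is no $p'$ with $[p']\subset[p]$ and $p'\Vdash\varphi$.
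\end{proof}

\section{One-Dimensional Subfields}

Let $\Fc$ be the set of subfields $k\subset F\subset K$ of transcendence degree one which are algebraically closed in $K$. For $F\in\Fc$, the extension $K|F$ is regular, and by Kummer theory $V(F)$ is the kernel of $V\to V(K\overline F)$. We write $C_F$ for the smooth projective curve with function field $F$. ``Almost all'' means all but finitely many. The goal of this section is the following.

\begin{theorem}\label{thm:subfields}
The subspaces $V(F)$, for $F\in\Fc$, form a definable family, and $V(F)$ determines $F$.
\end{theorem}

Let $X$ be a normal projective model of $K|k$ with a projective embedding. The {\bf support} of $a\in V$ is the union of the prime divisors $E\subset X$ with $\ord_E(a)\neq0$ in $\Lambda$. We write $\deg a$ for the degree of this reduced divisor, and call a subset of $V$ {\bf bounded on $X$} if $\deg$ is bounded on it. We use the following standard facts.

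\begin{fact}\label{fact:geometry}
Over an algebraically closed field $k$ of characteristic $\neq\ell$, the following hold:
\begin{enumerate}
\item For a smooth variety $U$, the classes in $V(k(U))$ which are unramified along all prime divisors of $U$ form the finite group $\mathrm H^1(U,\mu_\ell)$.
\item (Bertini-Noether) If a family of varieties has geometrically integral generic fibre, then so are its fibres over a dense open set. Hence a function which is not an $\ell$-th power on the geometric generic fibre is not an $\ell$-th power on a general fibre.
\item (Zariski-Matsusaka, \cite[\S10.5]{FJ08}) Let $y,z$ be algebraically independent elements of a function field $M|k$, with $\mathrm dz\neq0$. Then $k(y+cz)$ is algebraically closed in $M$ for almost all $c\in k$.
\end{enumerate}
\end{fact}

\subsection{Generic Test Valuations}

\begin{lemma}\label{lem:gauss}
Let $t\in K\smallsetminus k$, and let $S\subset k$ be a finite set containing $0$ and $1$. Suppose that the classes $[t-\lambda]$, $\lambda\in S$, are independent, and that a curve valuation $v$ is faithful on their span. Then $t$ is a $v$-unit with residue transcendental over $kv$, and the elements of $S$ lie in $\Oc_v$ and have distinct residues.
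\end{lemma}
\begin{proof}
The group $\D_v$ kills $k^\times U_v^1$. If $v(t)<0$, then $(t-1)/t\in U^1_v$. If $t\in\Oc_v$ has residue in $kv$, then $t$ or $t-1$ lies in $k^\times U_v^1$. Both contradict faithfulness, which proves the assertion about $t$. In the same way, $v(\lambda)<0$ would give $t-\lambda\in k^\times U_v^1$, and $v(\lambda-\mu)>0$ would give $(t-\lambda)/(t-\mu)\in U_v^1$.
\end{proof}

\begin{proposition}\label{prop:test}
For each $X$ there is an integer $g$ with the following property. For every finite subspace $B\subset V$ there is a non-empty cell $\Omega$ such that the following hold:
\begin{enumerate}
\item If $\bs\in\Omega$ and $v=v_\bs$ is a test valuation, then $v$ is faithful on $B$, $h_v=2g$, and $s_v(b)=\deg b$ for all $b\in B$.
\item The tuples as in (1) are dense in $\Omega$. They are comeagre if $K$ is countable.
\end{enumerate}
\end{proposition}
\begin{proof}
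\noindent\emph{Step 1: The curve.}
Represent the elements $b\in B$ by functions. Let $Y$ be the curve cut out on $X$ by $d-1$ general linear forms $H_1,\dots,H_{d-1}$. By the Bertini theorems \cite[Th\'eor\`eme 6.3]{Jou83}, $Y$ is smooth and connected, lies in the smooth locus of $X$, and meets the union of the divisors of these functions transversally. Moreover, its preimage in the normalization of $X$ in $K(\sqrt[\ell]B)$ is irreducible. Therefore:
\begin{itemize}
\item[$(*)$] The restriction $B\to V(k(Y))$ is injective, and $b|_Y$ has order $\not\equiv0\bmod\ell$ at exactly $\deg b$ points.
\end{itemize}
The genus $g$ of $Y$ does not depend on $B$.

Choose linear forms $H_0,H_d$ with no common zero on $Y$. Put $\pi_j:=H_j/H_0$ for $1\leq j<d$, put $t:=H_d/H_0$, and let $K_0:=k(\pi_1,\dots,\pi_{d-1},t)$. The projection $X\to\Pbb^d$ is finite, and
\[ [K:K_0]=[k(Y):k(t)]=\deg X=:\delta. \]
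The kernel of $V(k(t))\to V(k(Y))$ is finite, so it is supported on a finite set $\Delta\subset\Pbb^1$. After an affine change of $t$ we have $0,1\notin\Delta$.

Spread $Y\subset X\to\Pbb^d$ and the functions $b$ out over a finitely generated subring $R\subset k$ containing $1/\ell$. After enlarging $R$, every geometric fibre of $Y$ is a smooth connected curve of genus $g$ on which $t$ has degree $\delta$, the functions $b$ are units at its generic point, and $(*)$ holds on it. Choose a finite set $S\subset k\smallsetminus\Delta$ which contains $0,1$ and generates a ring containing $R$. The classes $[t-\lambda]$, $\lambda\in S$, are independent in $V(k(Y))$.

\vskip 5pt\noindent\emph{Step 2: The cell.}
Call a valuation $v$ of $K$ \emph{admissible} if $S\subset\Oc_v$, the element $t$ is a unit with residue transcendental over $kv$, and the values $v(\pi_j)$ are positive and rationally independent modulo $vk$. Such a valuation is monomial on $K_0$, and $K_0v=kv(\bar t)$. Its centre is the generic point of the fibre $\overline Y$ of $Y$ over $kv$. So $Kv$ contains $kv(\overline Y)$, which has degree $\delta$ over $K_0v$. By the fundamental inequality, $v$ is the only prolongation of $v|_{K_0}$, and
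\[ vK=vK_0,\qquad Kv=kv(\overline Y). \]
Let $\bs(v)$ be the basis of $\I_v$ dual to the $\pi_j$.

Let $\Omega$ be the set of curve tuples with $\sigma_i(\pi_j)=\delta_{ij}$ and $\sigma_i(1+\pi_j)=0$, for which the classes $[t-\lambda]$, $\lambda\in S$, have independent residues. It contains $\bs(v)$ for any admissible $v$ which is trivial on $k$, so it is a non-empty cell. For $\bs\in\Omega$, the conditions on $\pi_j$ and $1+\pi_j$ force $v_\bs(\pi_j)>0$. With Lemma \ref{lem:gauss}, this shows that $v_\bs$ is admissible. Assertion (1) now follows from $(*)$ and Lemma \ref{lem:count}(2).

\vskip 5pt\noindent\emph{Step 3: Density.}
Let $\bs\in\Omega$, put $v:=v_\bs$, and let $B'\subset K^\times$ be finite. We may assume that $v$ is not a test valuation. For admissible $u$ and $b\in B'$ one has $\delta\cdot u(b)=u(\mathrm N_{K|K_0}b)$. The norm is a quotient of two polynomials in $\pi,t$. So the value of $\bs(u)$ on $b$ is determined by the exponents of $\pi$ in the terms of least value of these polynomials. Consequently there are finitely many non-constant monomials $c_j\pi^{n_j}\in\mf_v$, with $c_j\in k^\times$, such that $\bs(u)$ agrees with $\bs$ on $B'$ for all admissible $u$ which are positive on them. We include $\pi_1,\dots,\pi_{d-1}$ among these monomials.

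Choose a valuation of $kv$ whose residue field is algebraic over a finite field, whose ring contains the residues of $S$, and for which the $[t-\lambda]$ remain independent on the reduction of $\overline Y$. It exists, because the last two requirements hold once the valuation ring contains a suitable finitely generated subring. Let $u$ be its composite with $v|_k$, a non-trivial valuation of $k$.

The inequalities $u(c_j)+n_j\cdot\gamma>0$ have a solution in an ordered extension of $uk$, namely the values of the $\pi_i$ under a refinement of $v$ which prolongs $u$. So they have a solution $\gamma\in(uk)^{d-1}$. Extend $u$ to the monomial valuation of $K_0$ with values in the lexicographic product $uk\times\Z^{d-1}$ given by $u(t)=0$ and $u(\pi_i)=(\gamma_i,e_i)$, where $e_i$ is the $i$-th basis vector. Its prolongation to $K$ is admissible, and its value group has no non-trivial $\ell$-divisible convex subgroup. It is therefore a test valuation, and $\bs(u)\in\Omega$ agrees with $\bs$ on $B'$.

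Finally, $v_\bs$ is a test valuation if and only if for each $c\in k^\times$ of infinite order there is $n\geq1$ with $v_\bs(c^{n+1}-c)\neq0$. For countable $k$ this is a $G_\delta$ condition on $\bs$, and a dense $G_\delta$ set is comeagre.
\end{proof}

\subsection{The Hurwitz Bound}

For a linearly independent tuple $\ab=(a_1,\dots,a_8)$ in $V$, and a curve valuation $v$ which is faithful on $\langle\ab\rangle$, put
\[ c_v(\ab):=h_v+s_v(a_1)+\dots+s_v(a_8). \]

\begin{lemma}\label{lem:hurwitz}
Let $x\in K\smallsetminus k$. There is an independent tuple $\ab$, with $\deg a_1>0$ on any prescribed model, such that the following holds. If a test valuation $v$ is faithful on $\langle\ab\rangle$, then $s_v([x-\lambda])\leq c_v(\ab)$ for all $\lambda\in k$.
\end{lemma}
\begin{proof}
Choose distinct $\lambda_1,\dots,\lambda_8\in k$ which include $0$ and $1$, and also $\ell$ in characteristic zero. The kernel of $V(k(x))\to V$ is finite. So after adding a general constant to $x$, the classes $a_i:=[x-\lambda_i]$ are independent, and $\deg a_1>0$ by Fact \ref{fact:geometry}(1).

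By Lemma \ref{lem:gauss}, the residue $\bar x$ is transcendental and the $\bar\lambda_i$ are distinct. In particular the characteristic $p$ of $kv$ is not $\ell$. Write $\bar x=y^{p^m}$, where $y:Y_v\to\Pbb^1$ is separable of degree $e$. Then $(a_i)_v=p^m[y-\mu_i]$ with distinct $\mu_i$. At most $s_v(a_i)$ points above $\mu_i$ are unramified, so the fibre has at most $s_v(a_i)+e/2$ points. The Hurwitz formula gives
\[ h_v-2\ \geq\ -2e+\sum_{i=1}^8\bigl(e/2-s_v(a_i)\bigr), \]
whence $2e\leq c_v(\ab)$. For any $\lambda$, the residue of $[x-\lambda]$ is $0$ or $p^m[y-\mu]$ for some $\mu$. So $s_v([x-\lambda])\leq2e$.
\end{proof}

\subsection{Bounded Sets}

For a prime divisor $E$, the element $\ord_E$ of $\g$ forms a C-pair with every element of $\D_E$. Therefore
\begin{equation}\label{eq:residue}
a\perp b,\quad \ord_E(a)=0\neq\ord_E(b)\quad\Longrightarrow\quad a|_E=0\text{ in }V(k(E)).
\end{equation}
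Note also that any two elements of $V(F)$, $F\in\Fc$, are orthogonal, by Fact \ref{fact:local}(6) for $F$.

\begin{lemma}\label{lem:cut}
Let $F\in\Fc$, let $A\subset V(F)$ be infinite, and let $\Bc\subset V$ be bounded on a model $X$ for which $X\to C_F$ is a morphism. Then $\Bc\cap A_0^\perp\subset V(F)$ for some finite $A_0\subset A$. In particular, $A^\perp=V(F)$.
\end{lemma}
\begin{proof}
Let $A_0$ span a space of dimension $n$. Suppose that a component $E$ of the support of some $b\in\Bc\cap A_0^\perp$ dominates $C_F$. By \eqref{eq:residue}, $k(E)$ contains $F(\sqrt[\ell]{A_0})$. So the intersection of $E$ with a general fibre $X_c$ has at least $\ell^n$ components, and $\ell^n\leq\deg E\cdot\deg X_c$ by B\'ezout's inequality. Hence, for large $n$, the set $\Bc\cap A_0^\perp$ lies in the group $V'$ of classes whose support is contained in fibres.

By Fact \ref{fact:geometry}(1) for the smooth locus of the geometric generic fibre, $V'/V(F)$ is finite. Let $b\in V'\smallsetminus V(F)$. For almost all $c$, the fibre $X_c$ is integral and $b|_{X_c}\neq0$. Since $A$ is infinite, some $a\in A$ has $\ord_c(a)\neq0$ at such a point. By \eqref{eq:residue}, $a$ is not orthogonal to any element of $b+V(F)$. It remains to add to $A_0$ one such $a$ for each non-zero coset. For the last assertion, let $\Bc$ be a single element.
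\end{proof}

\begin{proposition}\label{prop:pencil}
Let $\Bc\subset V$ be infinite, bounded on some model $X$, and pairwise orthogonal. Then $\Bc\subset V(F)$ for a unique $F\in\Fc$.
\end{proposition}
\begin{proof}
Let $\mathcal E$ be the set of components of the supports of elements of $\Bc$. It is infinite by Fact \ref{fact:geometry}(1). Its members have bounded degree, so they lie in a part of finite type of the Hilbert scheme of $X$. Take an open subset of a positive-dimensional component of their closure. We obtain a smooth variety $T$ and a flat family $\Zc\subset T\times X$ of distinct geometrically integral divisors, whose fibres belong to $\mathcal E$ over a dense subset of $T$.

Let $b\in K^\times$ represent an element of $\Bc$. By \eqref{eq:residue}, it is an $\ell$-th power on almost all members of $\mathcal E$. By Fact \ref{fact:geometry}(2) it is one on the geometric generic fibre, so $b\in k(T)^\times k(\Zc)^{\times\ell}$.

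Fix an integral curve $T_0\subset T$, and let $\Zc_0$ be its preimage in $\Zc$. Then $\Zc_0$ dominates $X$, and $k(\Zc_0)=K\cdot k(T_0)$ is finite over $K$. A regular system of parameters of $T$ along $T_0$ is also one of $\Zc$ along $\Zc_0$. Taking iterated leading coefficients with respect to it gives $b\in k(T_0)^\times k(\Zc_0)^{\times\ell}$. So if $\Phi\subset\overline K$ is the algebraic closure of $k(T_0)$, then $K\Phi$ contains the infinite Galois extension $K(\sqrt[\ell]{\Bc})$ of $K$.

\begin{claim*}
If $\Phi\neq\Phi'$ are algebraically closed subfields of $\overline K$ of transcendence degree one over $k$, then $K\Phi\cap K\Phi'$ has finite separable degree over $K$.
\end{claim*}
Indeed, let $K_0$ be generated by a transcendence basis of $\overline K|k$ which contains an element of each of $\Phi,\Phi'$. Let $N,N'$ be the normal subgroups of $G:=\Aut(\overline K|K_0)$ which fix $\Phi,\Phi'$ pointwise. Then $NN'=G$ by linear disjointness. The group $U:=\Aut(\overline K|KK_0)$ is open in both $G$ and $\Aut(\overline K|K)$. Finitely many two-sided translates of the closed subgroup $(N\cap U)(N'\cap U)$ cover $G$, so this subgroup is open. It fixes $K\Phi\cap K\Phi'$, and the claim follows.

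By the claim, $\Phi$ is stable under $\Aut(\overline K|K)$. So the minimal polynomials over $K$ of its elements have coefficients in $F:=K\cap\Phi$. Thus $F\in\Fc$ and $\Phi=\overline F$, whence $\Bc\subset V(F)$. The claim also gives uniqueness.
\end{proof}

\subsection{Proof of Theorem \ref{thm:subfields}}

By Proposition \ref{prop:pencil} and its claim, $V(F)$ determines $F$. Assume first that $K$ is countable. For an independent tuple $\ab=(a_1,\dots,a_8)$, let $\Bc(\ab)$ be the set of all $b\in V$ such that, in every cell, the following holds for a comeagre set of tuples $\bs$:
\begin{quote}
If $v=v_\bs$ is a test valuation which is faithful on $\langle\ab\rangle$, and $\bs$ kills $b$, then $s_v(b)\leq c_v(\ab)$.
\end{quote}
By Lemma \ref{lem:category}, the sets $\Bc(\ab)$ form a definable family. For $b\in\Bc(\ab)$, Proposition \ref{prop:test} with $B=\langle\ab,b\rangle$ gives $\deg b\leq2g+\sum\deg a_i$. So $\Bc(\ab)$ is bounded on every model.

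Consider the definable family of subspaces
\begin{equation}\label{eq:family}
\bigl(\Bc(\ab)\cap A_0^\perp\bigr)^\perp,
\end{equation}
indexed by the pairs $(\ab,A_0)$, with $A_0\subset V$ finite, for which $\Bc(\ab)\cap A_0^\perp$ is infinite and pairwise orthogonal. By Proposition \ref{prop:pencil} and Lemma \ref{lem:cut}, each member is some $V(F)$.

Conversely, given $F$, take $x\in F\smallsetminus k$ and take $\ab$ as in Lemma \ref{lem:hurwitz}. Then $\Bc(\ab)$ contains the infinitely many classes $[x-\lambda]$. By Lemma \ref{lem:cut} there is a finite $A_0\subset V(F)$ with $\Bc(\ab)\cap A_0^\perp\subset V(F)$. This intersection still contains all $[x-\lambda]$, so \eqref{eq:family} equals $V(F)$.

For arbitrary $K$ we use the same formulas. The structure $\Hb$ is uniformly interpretable in $\HF(K|k)$: the set $\Cc$ is an intersection of clopen sets indexed by $x\in K$, so $\perp$ is definable there as in Lemma \ref{lem:presented}. Algebraic dependence over $k$ is definable there too. Hence the statement that \eqref{eq:family} is the family of all $V(F)$ is a sentence about $\HF(K|k)$. By the L\"owenheim-Skolem theorem, this structure has a countable elementary substructure. The latter has the form $\HF(K_1|k_1)$ with $K_1|k_1$ again a function field of dimension $d$ over an algebraically closed field, and the sentence holds in it. \qed

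\section{Interpreting the Field}\label{sec:field}

In this section we prove Theorem \ref{main:finite}. By Theorem \ref{thm:subfields} we may quantify over $\Fc$. By Fact \ref{fact:geometry}(3), $\Fc$ has infinitely many rational members.

\subsection{Points}

\begin{lemma}\label{lem:trivial}
A curve valuation $v$ is trivial on $F\in\Fc$ if and only if the residue map is defined on $V(F)$ and has finite kernel there.
\end{lemma}
\begin{proof}
If $v$ is trivial on $F$, then $Kv|F$ is finite, and the kernel is finite by Kummer theory. Otherwise $\mf_v$ contains some $z\in F\smallsetminus k$. The elements $1+z^n$ of $U^1_v$ then have infinitely many classes in $V(k(z))$, hence in $V(F)$.
\end{proof}

For a cell $\Omega$ and a finite set $A\subset V(F)$, let $\Omega_{F,A}$ be the set of $\bs\in\Omega$ which kill $V(F)$, and whose centralizer kills no element of $V(F)\smallsetminus A$. These sets form a presented family. By Lemma \ref{lem:trivial}, for fixed $F$ their union is the set of curve tuples whose valuation is trivial on $F$.

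A curve valuation is trivial on $k$ exactly when it is trivial on some member of $\Fc$. Let $J_k$ be the closure of the union of the groups $\I_v$ of all such valuations. Then $J_k$ is presented. Its image in $\g(F)$ lies in the closed set $\bigcup_{c\in C_F}\Lambda\cdot\ord_c$, whose non-zero elements are isolated. So each non-zero element of the image is singled out by a condition on a finite subspace of $V(F)$, and its values are definable from that condition.

We have thus interpreted the set $C_F^\circ$ of points $c$ for which $\ord_c$ lies in the image of $J_k$. It contains $c$ whenever some prime divisor $E$ of a model satisfies $\ord_E|_F=\ord_c$, since $E$ can be refined to a flag of length $d-1$. Hence $C_F^\circ$ is cofinite in $C_F$.

For $\tau\in\g$ and $c\in C^\circ_F$, we say that $\tau$ {\bf lies over $c$} if $\tau|_{V(F)}$ is a non-zero multiple of $\ord_c$. The elements lying over $c$ form a presented set.

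\begin{lemma}\label{lem:centre}
For every $\tau\in J$ there is a valuation $w_\tau$ of $K$, trivial on $k$, with the following properties:
\begin{enumerate}
\item Whenever $\tau$ lies over $c\in C_F^\circ$, the centre of $w_\tau$ on $C_F$ is $c$.
\item $w_\tau$ refines every valuation $v$, trivial on $k$, for which $\tau\in\D_v\smallsetminus\I_v$.
\end{enumerate}
\end{lemma}
\begin{proof}
Choose $w$ with $\tau\in\I_w$, and let $w_\tau$ be its coarsening with ring $k\cdot\Oc_w$. In (1), the valuation $\ord_c$ is a coarsening of $w|_F$ by Fact \ref{fact:local}(2). So its maximal ideal is a $k$-subspace of $\mf_w$, and therefore lies in $\mf_{w_\tau}$. In (2), $w$ refines $v$ by Fact \ref{fact:local}(5), so $k\cdot\Oc_w\subset\Oc_v$.
\end{proof}

\subsection{Morphisms}

Let $F,F'\in\Fc$. By a {\bf morphism} $C_F\to C_{F'}$ we mean the map on points induced by a $k$-embedding $F'\to F^\pf$. If $F'=k(x)$, the morphisms correspond to the elements of $F^\pf\smallsetminus k$.

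Let $v$ be a curve valuation which is trivial on $F$ and on $F'$. The image of $Y_v$ is an irreducible curve $\Gamma_v\subset C_F\times C_{F'}$ which dominates both factors. Put
\[ R_v:=\{(c,c')\in C_F^\circ\times C_{F'}^\circ:\text{some $\tau\in J\cap\D_v$ lies over both $c$ and $c'$}\}. \]
By Lemma \ref{lem:centre}, $R_v\subset\Gamma_v$. By Lemma \ref{lem:count}(1), $R_v$ contains the image of each point of $Y_v$ above $C_F^\circ\times C_{F'}^\circ$ at which both ramification indices are prime to $\ell$. So $R_v$ is cofinite in $\Gamma_v$.

For a non-empty set $Z=\Omega_{F,A}\cap\Omega_{F',A'}$, let $R_Z$ be the union of the sets $R_{v_\bs}$, $\bs\in Z$. Membership in $R_Z$ is the non-emptiness of a presented set, so the $R_Z$ form a definable family. We call $R_Z$ a {\bf chart} if it is the graph of a partial function.

\begin{lemma}\label{lem:chart}
In the context above, the following hold:
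\begin{enumerate}
\item Every chart is the restriction of a morphism to a cofinite set.
\item Let $F'=k(x)\neq F$ and $f\in F^\pf\smallsetminus k$. There is a curve valuation $v$, trivial on $F$, with $v(x-f)>0$. For every such $v$, the morphism $f$ has a chart containing $R_v$.
\end{enumerate}
\end{lemma}
\begin{proof}
If $R_Z$ is a chart, then any two of the curves $\Gamma_v$ have infinitely many points in common, so they are equal. This curve is generically one-to-one over $C_F$, hence purely inseparable over it. This proves (1).

For (2), complete $x$ to a transcendence basis $x,z_1,\dots,z_{d-2}$ of $K|F$. The flag $x=f$, $z_1=0,\dots,z_{d-2}=0$ defines a valuation of $F(x,z_1,\dots,z_{d-2})$, and any prolongation to $K$ is as required.

Every $v$ as in (2) is also trivial on $k(x)$. Let $\pi\in K$ be a Frobenius power of $x-f$ (in characteristic zero, $x-f$ itself). The condition $v_\bs(\pi)\neq0$ is open. So we can choose $Z$ which contains a tuple defining $v$, and on which this condition holds. For $\bs\in Z$ both $x$ and $f$ are $v_\bs$-units. Hence $v_\bs(\pi)>0$, and $\Gamma_{v_\bs}$ is the graph of $f$.
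\end{proof}

Let $\Mor(F,F')$ be the set of composites of two charts, from $C_F$ through some $C_{F''}$ to $C_{F'}$, modulo agreement at almost all points. It is an interpretable set of morphisms. If $F'$ is rational, it is the set of \emph{all} morphisms, as we may take $F''$ rational and distinct from $F,F'$. For $f\in\Mor(F,F')$ we write $f(c)\doteq c'$ if some representative of $f$ sends $c$ to $c'$. This relation is definable, implies $f(c)=c'$, and is equivalent to it for almost all $c$.

By L\"uroth's theorem, $F_0\in\Fc$ is rational if and only if $\Mor(F,F_0)\neq\varnothing$ for all $F\in\Fc$. So rationality is definable. Our first parameter is a rational $F_0$.

\subsection{The Constants}

The invertible elements of the interpretable monoid $\Mor(F_0,F_0)$ form the group $\PGL_2(k)$ in characteristic zero. In positive characteristic they form $\PGL_2(k)\rtimes\Z$, where $\Z$ is generated by Frobenius. In both cases the subgroup $G$ generated by the involutions is $\PGL_2(k)$, and it is definable by means of finite sequences.

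A non-trivial element of $G$ is unipotent exactly when its centralizer has index $>2$ in its normalizer, and these normalizers are the Borel subgroups. So the action of $G$ on $\Pbb^1(k)$, regarded as the set of Borel subgroups, is interpretable. Our next parameters are three distinct points of this set. Let $x$ be the generator of $F_0$ which takes the values $0,1,\infty$ at them. The translations and the homotheties in $G$ define the field structure of $k$ on $\Pbb^1(k)\smallsetminus\{\infty\}$.

We must still match this copy of $\Pbb^1(k)$ with $C^\circ_{F_0}$. For $c\in C_{F_0}^\circ$, put $G_c:=\{g\in G:g(c)\doteq c\}$. This set lies in the stabilizer of $c$, so it is the stabilizer whenever it is a Borel subgroup.

\begin{lemma}\label{lem:borel}
For almost all $c$, the set $G_c$ is a Borel subgroup. Hence $c\mapsto x(c)$ is definable on a definable cofinite subset of $C^\circ_{F_0}$.
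\end{lemma}
\begin{proof}
By Fact \ref{fact:geometry}(3) there is $k(y)\in\Fc$ with $\mathrm dx\wedge\mathrm dy\neq0$. Let $U$ be a model on which $(x,y):U\to\mathbb A^2$ is smooth. Almost every $c$ is $x(P)$ for some $P\in U$. Put $\mu:=y(P)$. The fibres of $x$ and $y$ are smooth at $P$, so $c\in C_{F_0}^\circ$ and $\mu\in C^\circ_{k(y)}$.

Let $h$ be a M\"obius transformation with $h(c)=\mu$. There is a regular system of parameters $y-h(x),z_1,\dots,z_{d-2},x-c$ at $P$. The first $d-1$ of these define a curve valuation $v$, and both $x-c$ and $y-\mu$ are uniformizers of $Y_v$ at $P$. So $(c,\mu)\in R_v$. By Lemma \ref{lem:chart}(2), $h$ has a chart defined at $c$, and $h^{-1}$ has a chart defined at $\mu$. Every element of the stabilizer of $c$ is $h_2^{-1}h_1$ for two such transformations.
\end{proof}

\subsection{The Field Operations}

Using the coordinate $x$, we have a bijection
\[ K^\pf=k\ \sqcup\ \bigsqcup_{F\in\Fc}\Mor(F,F_0), \]
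and the right-hand side is interpretable. We say that $\tau\in J$ {\bf evaluates} $f\in\Mor(F,F_0)$ to $\lambda\in k$ if there are $c,c'$ such that $\tau$ lies over $c$, $f(c)\doteq c'$, and the map of Lemma \ref{lem:borel} sends $c'$ to $\lambda$. A constant is evaluated to itself.

\begin{lemma}\label{lem:operations}
Let $f_1,f_2,f_3\in K^\pf$. Then $f_1+f_2=f_3$ if and only if $\lambda_1+\lambda_2=\lambda_3$ whenever a single $\tau\in J$ evaluates each $f_i$ to $\lambda_i$. The same holds for products.
\end{lemma}
\begin{proof}
If $\tau$ evaluates $f_i$ to $\lambda_i$, then $\lambda_i$ is the residue of $f_i$ under $w_\tau$, by Lemma \ref{lem:centre}. This gives one implication.

Conversely, let $P$ be a general closed point of a smooth model. For non-constant $f_i\in F_i^\pf$, the map to $C_{F_i}$ is smooth at $P$, and the image $c_i$ of $P$ avoids the finitely many exceptional points above. The exceptional divisor of the blow-up of $P$ gives $\tau\in J$ which restricts to $\ord_{c_i}$ on each $F_i$. So $\tau$ evaluates each $f_i$ to $f_i(P)$. An identity which holds at general points holds in $K^\pf$.
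\end{proof}

For given points $c_i$, the existence of $\tau\in J$ over all of them is the non-emptiness of a presented set. So the field operations are definable, and we have interpreted $K^\pf|k$.

\subsection{Proof of Theorem \ref{main:finite}}

It remains to define the map to $V$. For $f\in K^\pf\smallsetminus k$, let $F_f$ be the member of $\Fc$ whose perfect closure contains $f$.

\begin{claim*}
If $[f]\neq0$, then $\Lambda\cdot[f]$ is the intersection of the subspaces $V(F_{fh^\ell})$, $h\in(K^\pf)^\times$.
\end{claim*}
\begin{proof}
We may assume that $f\in K$. Let $b\in K^\times$ with $[b]\notin\Lambda\cdot[f]$. Put $\phi:=\sqrt[\ell]f$ and $M:=K(\phi,\sqrt[\ell]b)$. The forms $\mathrm d\log(\phi h)$, $h\in K^\times$, span the differentials of $M|k$, because their differences do. So $\mathrm d(\phi h_1)\wedge\mathrm d(\phi h_2)\neq0$ for some $h_1,h_2\in K^\times$. By Fact \ref{fact:geometry}(3), $k(\phi h)$ is algebraically closed in $M$ for some $h=h_1+ch_2$. If $[b]=[b']$ with $b'\in F_{fh^\ell}$, then $\sqrt[\ell]{b'}\in k(\phi h)\subset K(\phi)$. This contradicts Kummer theory.
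\end{proof}

So $f\mapsto\Lambda\cdot[f]$ is definable. Our last parameter is a generator $a_0$ of $\Lambda\cdot[x]$. Let $\theta$ be the multiple of the canonical map with $\theta(x)=a_0$. If $[f]$ and $[x]$ are independent, then $\theta(f)$ is the only $a\in\Lambda\cdot[f]$ with $a+a_0\in\Lambda\cdot[fx]$. Otherwise $f/x^n$ is an $\ell$-th power for some $n$, and $\theta(f)=na_0$. Thus $\theta$ is definable. All our parameters range over non-empty definable sets, so assertions (1) and (2) follow from Lemma \ref{lem:coding}.

Since $\Hb$ has finite sets, it interprets $\HF(K^\pf|k)$. In turn, $\HF(K^\pf|k)$ interprets $\Hb$, as in the proof of Theorem \ref{thm:subfields}. In one direction, $\theta$ gives a definable isomorphism from the doubly interpreted copy of $\Hb$ to $\Hb$. In the other direction, the points of the curves $C_F$, and the orders and values of functions at them, are definable in $\HF(K^\pf|k)$. So, with $x$ as a parameter, one can match an element of $\Mor(F,F_0)$ with the unique function which takes the same values at almost all points. This gives the bi-interpretation. \qed

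\begin{proof}[Proof of Corollary \ref{cor:effective}]
Equation \eqref{eq:C} remains true if $a\perp b$ is replaced by the vanishing of the symbol $\{a,b\}$. So, as in Lemma \ref{lem:presented}, $\perp$ is definable in the hereditarily finite sets over the given data, and these are computable from the data. A fixed finite list of formulas can be evaluated using a fixed number of Turing jumps. The algorithm takes the first admissible parameter, and the first representative of each element of the interpreted field.
\end{proof}

\section{Proofs of the Remaining Theorems}

\subsection{Finite Subspaces in the Dual Structure}

\begin{lemma}\label{lem:split}
Let $B\subset W\subset V$ be finite subspaces. There is a prime divisor $E$ on a model of $K|k$ such that $B$ is the annihilator of $\D_E$ in $W$.
\end{lemma}
\begin{proof}
Put $M:=K(\sqrt[\ell]B)\subset M':=K(\sqrt[\ell]W)$. Apply Fact \ref{fact:geometry}(3) to a non-constant primitive element of $M|K$ and a suitable element of $K$. We find $z$ with $M=K(z)$ such that $k(z)$ is algebraically closed in $M'$.

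Take a smooth affine model of $K$ over which $M'$ is \'etale, and over which $z$ generates the normalization in $M$. For almost all $\lambda\in k$, the equation $z=\lambda$ defines an integral divisor in the normalizations in both $M$ and $M'$. Let $E$ be the prime divisor of $K$ below. It splits in $M$, since $z$ has residue in $k$. So its decomposition group in $\Gal(M'|K)$ is $\Gal(M'|M)$, which is the assertion.
\end{proof}

\begin{proposition}\label{prop:dual}
For each $K|k$ there is a formula among whose instances in $\Db(K)$ are all the finite subspaces of $V$.
\end{proposition}
\begin{proof}
In this proof, ``definable'' means definable with parameters in $\Db(K)$.

\vskip 5pt\noindent\emph{Step 1: Each $V(F)$ is definable.}
Let $J'$ be the set of $\sigma$ which agree, on each set of $m_0$ elements of $V$, with an element whose centralizer is not a C-set. It is definable, contains $J$, and consists of valuative elements by Lemma \ref{lem:bounded}. By the proof of Lemma \ref{lem:count}(1), replacing $J$ with $J'$ does not change $J_v$. So for each \emph{fixed} integer $N$, the conditions $s_v(a)\leq N$ and $h_v\leq N$ on curve tuples are first-order.

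Let $F\in\Fc$. Choose a model $X$ mapping to $C_F$, an element $x\in F\smallsetminus k$, and a tuple $\ab$ as in Lemma \ref{lem:hurwitz}. With $g$ as in Proposition \ref{prop:test}, put $N:=2g+\sum\deg a_i$. Let $\mathcal T$ be the definable family of curve valuations $v$ which are faithful on $\langle\ab\rangle$ and satisfy $s_v(a_1)>0$ and $c_v(\ab)\leq N$. These are test valuations by Lemma \ref{lem:count}(3).

Let $\Bc$ be the set of $b\in V$ with $s_v(b)\leq N$ for all $v\in\mathcal T$ such that $\I_v$ kills $b$. It contains every $[x-\lambda]$ by Lemma \ref{lem:hurwitz}, and it is bounded on $X$ by Proposition \ref{prop:test}. By Lemma \ref{lem:cut}, $V(F)=(\Bc\cap A_0^\perp)^\perp$ for some finite $A_0$.

\vskip 5pt\noindent\emph{Step 2: Triviality on $F$.}
Consider the non-zero $\sigma$ whose centralizer is not a C-set. Let $N_\sigma$ be the annihilator of $\D_{v_\sigma}$ in $V(F)$. We give a definable condition $T_F(\sigma)$ which holds if $N_\sigma$ is finite, and which implies that $v_\sigma$ is trivial on $F$.

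If $k$ is algebraic over a finite field, we require that $N_\sigma$ has codimension $\geq2$ in $V(F)$. Otherwise we require that some $v\in\mathcal T$ is faithful on $N_\sigma$. This holds for finite $N_\sigma$ by Proposition \ref{prop:test}. Such a $v$ is non-trivial on $k$. If $v_\sigma$ were non-trivial on $F$, then $\mf_v\cap\mf_{v_\sigma}$ would contain some $z\in F\smallsetminus k$, and the classes $[1+z^n]\in N_\sigma$ would contradict faithfulness.

\vskip 5pt\noindent\emph{Step 3: Divisors.}
Let $t_1,\dots,t_d$ be a transcendence basis of $K|k$, with $t_i\in F_i\in\Fc$, and put $K_j:=k(t_i:i\neq j)$. Let $P_j$ be the definable set of $\sigma$ as in Step 2 for which the following hold:
\begin{itemize}
\item $T_{F_i}(\sigma)$ holds for all $i\neq j$.
\item The centralizer of $\sigma$ contains a C-set $(\tau_i)_{i\neq j}$ which is dual to some classes $b_i\in V(F_i)$, $i\neq j$.
\end{itemize}
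For $\sigma\in P_j$, the fields $F_i$, $i\neq j$, embed in $Kv_\sigma$. Their compositum there has transcendence degree $d-1$ by Fact \ref{fact:local}(6). So $v_\sigma$ is a place of the one-variable function field $K|K_j$. Conversely, the order function of any such place $E$ lies in $P_j$. For the second condition, take a flag on $k(E)$ above a general point $t_i=\lambda_i$; its ramification index over $K_j$ is prime to $\ell$.

\vskip 5pt\noindent\emph{Step 4: Conclusion.}
Let $B\subset V$ be a finite subspace. By weak approximation, there is $u_j\in V$ which has order $1$ at each of the finitely many places of $K|K_j$ where $B$ ramifies. Then $B$ is contained in
\[ W:=\{b\in V:\text{for all $j$ and all }\sigma\in P_j,\ \sigma(u_j)=0\Rightarrow\sigma(b)=0\}. \]
Every prime divisor of the normalization of $\mathbb A^d$ in $K$ is a place of some $K|K_j$. So $W$ is finite by Fact \ref{fact:geometry}(1). By Lemma \ref{lem:split}, $B$ is the annihilator in $W$ of the centralizer of a single element of $\g$. The formula which says this does not depend on $B$.
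\end{proof}

\subsection{Proof of Theorem \ref{main:dual}}

The formula of Proposition \ref{prop:dual} may also have infinite instances, which we now remove. By the proof of Lemma \ref{lem:coding}, it gives formulas among whose instances are all finite subsets of $V$ and of $V^2$. Call these instances \emph{coded}. Consider the coded sets $E\subset V$ with the following two properties:
\begin{itemize}
\item For each $e\in E$, some $\sigma\in\g$ kills $E\smallsetminus\{e\}$ but not $e$.
\item Some coded relation is a linear order on $E$ in which every non-empty set $E\cap\ker\sigma$ has a least and a greatest element.
\end{itemize}
The first property makes $E$ independent, so that all its subsets have the form $E\cap\ker\sigma$. The second then makes $E$ finite. The span of $E$ is definable as its double annihilator.

We obtain a formula $\psi$ whose instances in \emph{every} $\Db(L)$ are finite subspaces, and whose instances in $\Db(K)$ are all of them. A coset is given by a finite subspace and an element of $\g$. So $\Db(K)$ interprets $\Fb(K)$, and Theorem \ref{main:finite} applies.

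Next we interpret $\Db(K)$ in the abstract group $\Pi_K$, uniformly in $K$. The elements of order dividing $q$ form an abelian normal subgroup $Q$, dual to $K'^\times/q$, and $\Pi_K/Q=\Gc_K^c$. Identify $\Lambda$ with a subgroup of $\mathbb F_q^\times$. Then $Q$ is the product of its eigenspaces $Q_a$ under $\g$, indexed by the continuous characters $a\in V$.

Each $Q_a$ is non-zero. Indeed, for $a\neq0$ the group $K(\sqrt[\ell]a)^\times/q$ embeds in $K'^\times/q$. It maps onto the regular representation of $\Gal(K(\sqrt[\ell]a)|K)$, by taking orders above a split prime divisor (Lemma \ref{lem:split}).

It follows that $\g$ is the quotient of $\Pi_K$ by the centralizer of $Q$. The sort $V$ is the set of characters by which $\Pi_K$ acts on its normal subgroups of order $q$. Finally, $\Cc$ is the image of the set of pairs which commute modulo $Q$. All three descriptions are first-order. \qed

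\subsection{Proof of Theorem \ref{main:sentence}}

Write $K=k(x_1,\dots,x_{d+1})$, where $x_1,\dots,x_d$ are algebraically independent and $f(c;x)=0$ for an irreducible polynomial with coefficient tuple $c\in k^n$. Let $\mathfrak p\subset\Z[T_1,\dots,T_n]$ be the ideal of relations of $c$. As $\mathfrak p$ is finitely generated, there is a sentence about $\HF(L^\pf|l)$ which asserts the existence of $c'\in l^n$ and $x'_1,\dots,x'_{d+1}$ such that the following hold:
\begin{itemize}
\item The ideal of relations of $c'$ is $\mathfrak p$.
\item $x_1',\dots,x_d'$ are algebraically independent over $l$, and $f(c';x')=0$.
\item $L^\pf$ is purely inseparable over $l(x')$.
\end{itemize}
In case (1), we add that $l$ has the same absolute transcendence degree as $k$. If the sentence holds, then in either case there is an isomorphism $k\to l$ which sends $c$ to $c'$. It extends to $k(x)\cong l(x')$, and hence to the perfect closures.

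By the uniformity in Theorem \ref{main:finite}, this sentence translates into one about $\Fb(L)$. For $\Db(L)$, we add that the instances of $\psi$ include $0$ and are closed under adjoining a vector. They are then all the finite subspaces, so our formulas interpret $\Fb(L)$. The case of $\Pi_L$ follows, because it interprets $\Db(L)$ uniformly. \qed

\subsection{Proof of Theorem \ref{main:negative}}

Let $d=2$. Call a valuation $v$ of $K$ {\bf primitive} if $\I_v\neq0$ and all proper coarsenings of $v$ have trivial inertia. Since inertia groups are finite, Fact \ref{fact:local}(2) shows that every $w$ with $\I_w\neq0$ has a primitive coarsening. Distinct primitive valuations are incomparable.

\begin{claim*}
The sum of the groups $\D_v$, over all primitive $v$, is direct.
\end{claim*}
\begin{proof}
Suppose that $\tau_1+\dots+\tau_n=0$, where $n\geq2$ and $\tau_i\in\D_{v_i}$ for distinct primitive $v_i$. Let $u$ be the finest coarsening of $v_1$ which is also a coarsening of another $v_i$. Then $\I_u=0$, so it suffices to show that $\tau_1$ kills every $a\in U_u$.

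Say that $v_1,\dots,v_m$ are those $v_i$ which refine $u$. On $Ku$, the valuation $v_1/u$ is independent of each of $v_2/u,\dots,v_m/u$. By approximation, there is $\bar b\in Ku$ close to $\bar a$ for the first of these, and close to $1$ for the others. The valuations $u,v_{m+1},\dots,v_n$ are pairwise incomparable. So by the Chinese remainder theorem, $\bar b$ has a lift $b$ which lies in $U^1_{v_i}$ for $i>m$. Then $b/a\in U^1_{v_1}$ and $b\in U^1_{v_i}$ for all $i>1$. Hence $\tau_1(a)=\tau_1(b)=0$.
\end{proof}

By Abhyankar's inequality and Fact \ref{fact:local}, a primitive valuation has one of three types:
\begin{enumerate}
\item[(i)] $\D_v=\I_v$ has dimension two, and it is a C-set.
\item[(ii)] $\dim\I_v=1$, and $Kv|kv$ is a function field in one variable. The dimension of $\D_v/\I_v$ depends only on the cardinality $|kv|$. The C-pairs in $\D_v$ are the pairs which are dependent modulo $\I_v$.
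\item[(iii)] $\D_v=\I_v$ has dimension one.
\end{enumerate}
Dependent pairs are always C-pairs. By Fact \ref{fact:local}(4), every other C-pair lies in some $\D_v$ of type (i) or (ii). In view of the claim, $\Gb(K)$ is determined up to isomorphism by the following cardinals:
\begin{itemize}
\item The number of valuations of type (i).
\item For each value of $|kv|$, the number of valuations of type (ii).
\item The codimension in $\g$ of the sum of the groups $\D_v$ of these two types.
\end{itemize}
We show that these depend only on $k$.

Write $K$ as a finite extension of $K_0=k(x,y)$. Restriction of valuations is surjective with finite fibres. It preserves $kv$, the residual transcendence degree, the chain of coarsenings and $\dim\I_v$. So it preserves primitivity and type. Thus the first two kinds of cardinals agree for $K$ and $K_0$, provided that those of $K_0$ are zero or infinite.

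For this it suffices to see that a non-trivial valuation of $K_0=k(\Pbb^2)$ has an infinite orbit under $\PGL_3(k)$. This group is infinite and simple, so a valuation with finite orbit is fixed. The functions $x$, $1/x$ and $cx$, for $c\in k^\times$, lie in one orbit, so they are all units. Hence the valuation is trivial on $k$. Its centre on $\Pbb^2$ is invariant, so the valuation is trivial.

Finally, the codimension is at most $\dim\g=2^{|k|}$. By the claim, it is at least the number of valuations of type (iii). Let $u$ be a valuation of $k$. Compose its Gauss extension to $K_0$ with the valuation of $ku(x,y)$ obtained by sending $y$ to a transcendental series in $ku[[x]]$. The result has type (iii), and it determines both $u$ and the series. If $k$ is countable, there are $2^{\aleph_0}$ such series. If $k$ is uncountable, there are $2^{|k|}$ choices of $u$, as one sees from a transcendence basis. So the codimension is $2^{|k|}$, which proves that $\Gb(K)\cong\Gb(L)$.

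For the pro-$\ell$ statement, note that $K^\times/k^\times$ is a free abelian group. For $v$ of type (i) or (ii), so are $K^\times/k^\times U_v$ and $K^\times/k^\times U^1_v$. Their $\Z_\ell$-duals $\g^\infty$, $\I_v^\infty$ and $\D_v^\infty$ are therefore torsion-free and $\ell$-adically complete, with reductions $\g$, $\I_v$ and $\D_v$. Such a module is the $\ell$-adic completion of the free module on any lift of a basis of its reduction.

Choose matching bases of $\g(K)$ and $\g(L)$ adapted to these groups $\I_v\subset\D_v$, and lift them compatibly. We obtain an isomorphism $\g^\infty(K)\cong\g^\infty(L)$ which matches the pairs $\I_v^\infty\subset\D_v^\infty$. By \cite[Lemma 2.1, Theorems 2.3 and 5.4]{Top15}, the description of the C-pairs given above also holds with $\Z_\ell$-coefficients. So this isomorphism preserves C-pairs. \qed

\end{document}
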